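\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Tangency and cutting estimates]{Tangency and cutting estimates for circles and pseudo-parabolas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $n$ circles in the plane have $O_\varepsilon(n^{4/3+\varepsilon})$ tangencies, and that $n$ circles or pseudo-parabolas can be cut into $O_\varepsilon(n^{4/3+\varepsilon})$ pseudo-segments. In both problems the exponent $4/3$ is sharp and replaces $3/2$. No spacing condition is imposed. The proof turns the transversality of the tangent planes of the cone over the parabola into two-scale inequalities, which improve any exponent larger than $4/3$. As an application we obtain new incidence bounds for circles and essentially sharp ones for parabolas.
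\end{abstract}

\maketitle

\section{Introduction}

We count tangencies and lenses in families of plane curves, any two of which meet at most twice. The model is the space of polynomials of degree at most two. Two graphs are tangent exactly when the difference of the polynomials lies on the cone over the parabola,
\begin{equation*}
\Gamma = \{ h(\,\cdot - t)^2 : h, t \in \R \}.
\end{equation*}
The tangent plane of $\Gamma$ along the generator with parameter $t$ is $\{q : q(t) = 0\}$. These planes are transversal: a non-zero vector lies in at most two of them. Our estimates rest on this fact.

\subsection{Tangency estimates for circles}

A \emph{tangency} of a family of circles consists of a point and a line which is tangent at this point to at least two of the circles. Wolff \cite{Wolff1999} asked how many tangencies $n$ circles can have, as a discrete model for circular Kakeya problems. The extremal configurations for the Szemer\'edi--Trotter theorem give $\gtrsim n^{4/3}$ tangencies, and $4/3$ is the expected exponent.

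Wolff \cite{Wolff1999,Wolff2000} obtained the upper bound $O_\varepsilon(n^{3/2+\varepsilon})$ by the method of \cite{CEGSW1990}. Ellenberg--Solymosi--Zahl \cite{ESZ2016} proved $O(n^{3/2})$ by the polynomial method. For well-spaced circles, Maldague--Ortiz \cite{MaldagueOrtiz2025} reached $O_\varepsilon(n^{25/18+\varepsilon})$ by refined decoupling for the cone. For general families we know of no earlier exponent below $3/2$.

\begin{theorem}[Tangency estimate for circles]
\label{thm:Tangencies}
For every $\varepsilon > 0$, any $n$ circles in the plane have $\lesssim_\varepsilon n^{\frac43+\varepsilon}$ tangencies. In particular, if no three of them are mutually tangent at one point, then there are $\lesssim_\varepsilon n^{\frac43+\varepsilon}$ tangent pairs.
\end{theorem}

\subsection{Cutting estimates for pseudo-parabolas}

A family of \emph{pseudo-parabolic arcs} consists of graphs of continuous functions on compact intervals, any two of which have at most two common points. A common point which is interior to both arcs, and at which they do not cross, is counted twice. Two arcs with two common points enclose a \emph{lens}. Arcs which pairwise meet at most once are called \emph{pseudo-segments}.

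Tamaki--Tokuyama \cite{TamakiTokuyama1998} raised the problem of how many cuts are needed to turn $n$ pseudo-parabolas into pseudo-segments. They showed that $O(n^{5/3})$ cuts suffice and that $\gtrsim n^{4/3}$ may be necessary. Aronov--Sharir \cite{AronovSharir2002} obtained $O_\varepsilon(n^{3/2+\varepsilon})$ for circles. For pseudo-parabolas the bound was lowered to $O(n^{8/5})$ in \cite{ANPPSS2004}, to $O(n^{3/2}\log n)$ by Marcus--Tardos \cite{MarcusTardos2006}, and to $O(n^{3/2})$ by Janzer--Janzer--Methuku--Nagy \cite{JJMN2024}. The last bound is the best one known to us, also for circles. We determine the exponent.

\begin{theorem}[Cutting estimate for pseudo-parabolas]
\label{thm:Cutting}
For every $\varepsilon > 0$, any $n$ pseudo-parabolic arcs can be cut into $\lesssim_\varepsilon n^{\frac43+\varepsilon}$ pseudo-segments. The same is true for any $n$ circles.
\end{theorem}

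\subsection{Incidence estimates for circles and parabolas}

The works \cite{AronovSharir2002,ANPPSS2004,MarcusTardos2006,JJMN2024} bound the number of incidences between $m$ points and $n$ circles by $O(m^{2/3}n^{2/3} + m^{6/11}n^{9/11} + m + n)$. For $m=n$ this is $O(n^{15/11})$. Theorem \ref{thm:Cutting} gives $O_\varepsilon(n^{4/3+\varepsilon})$, and more generally the following.

\begin{theorem}[Incidence estimate for circles and parabolas]
\label{thm:Incidences}
The number of incidences between $m$ points and $n$ circles in the plane is
\begin{equation}
\label{eq:Incidences}
\lesssim_\varepsilon m^{\frac23} n^{\frac23} + m^{\frac12+\varepsilon} n^{\frac56} + m + n.
\end{equation}
The same bound holds for $n$ graphs of polynomials of degree at most two.
\end{theorem}

\begin{remark}
Up to the factor $m^\varepsilon$, the bound \eqref{eq:Incidences} is sharp for parabolas for all $m$ and $n$, and for circles when $m \geq n$; see Section \ref{subsection:Examples}. We do not decide whether the second term is needed for circles.
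\end{remark}

\subsection{Transversality and induction on scales}

Our argument resembles, in a discrete setting, the scheme by which Schippa \cite[Section~4]{Schippa2025}, extending Guth--Wang--Zhang \cite{GWZ2020}, proves square function estimates for cones over quadratic manifolds. There, transversality of separated tangent spaces shows that a difference of two frequencies lies in the ends of only boundedly many planks. This permits sorting into coarser planks, and a two-scale inequality is then iterated. Our counterpart of the overlap estimate is Lemma \ref{lem:Overlap}. No Fourier analytic estimate is used. Since the curves may be clustered arbitrarily, we define the scales by counting tangencies.

Compare the two curves at a tangency. At most pairs of scales, one of the two arcs is much shorter than the other, and by the overlap estimate it then behaves like a point. An assumed cutting estimate improves the resulting incidence problem, and this in turn improves the cutting estimate. This feedback is the new ingredient, and its fixed point is $4/3$.

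The random sampling arguments go back to \cite{HausslerWelzl1987,ClarksonShor1989,CEGSW1990}. The combination of a cutting estimate with a decomposition of the dual space is due to Aronov--Sharir \cite{AronovSharir2002}.

\medskip

\emph{Outline of the paper.} Section \ref{section:Preliminaries} introduces contact systems and states the combinatorial estimate behind all three theorems. Section \ref{section:Sorting} contains the sorting estimates. In Section \ref{section:Induction} we derive the two-scale inequalities and carry out the induction. Theorems \ref{thm:Tangencies}, \ref{thm:Cutting} and \ref{thm:Incidences} are deduced in Section \ref{section:Applications}, which ends with examples.

\smallskip

\textbf{Basic notation:}
\begin{itemize}
\item $|A|$ is the cardinality of $A$. We write $X \lesssim Y$ for $X \leq CY$.
\item Given a large parameter $\alpha$, we write $X \lessapprox Y$ for $X \leq C (\log \alpha)^C Y$, and $X \approx Y$ for $X \lessapprox Y \lessapprox X$. The constant $C$ does not depend on $\alpha$. In the conclusion of a lemma it may depend on the constants in the hypotheses.
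\item A dyadic interval of length $2^k$ is a set of integers $\{ 2^k j, \ldots, 2^k(j+1)-1\}$.
\end{itemize}

\section{Preliminaries}
\label{section:Preliminaries}

\subsection{Contact systems}

Let $T$ be a finite linearly ordered set of \emph{positions}. An \emph{arrangement} is a finite set $V$ with a linear order $<_t$ for each $t \in T$, such that the relative order of any two elements changes at most twice as $t$ increases. If $u <_t v$, we say that $v$ is above $u$ at $t$.

\begin{definition}
A \emph{contact system} consists of two arrangements $W$ and $V$ over the same set $T$, a set of edges $E \subseteq W \times V$, and a map $x : E \to T$ with the following property. Whenever $uv$ and $uv'$ are distinct edges with a common vertex $u$, on either side, we have
\begin{equation}
\label{eq:Contact}
v' <_{x(uv)} v.
\end{equation}
\end{definition}

The definition is symmetric in $W$ and $V$. By \eqref{eq:Contact}, \emph{two neighbors $v,v'$ of $u$ change their order between $x(uv)$ and $x(uv')$}. We say that an edge $e$ lies over an interval $I$ if $x(e) \in I$.

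\begin{theorem}[Edge estimate for contact systems]
\label{thm:Contact}
A contact system with $N$ vertices has $\lesssim_\varepsilon N^{\frac43+\varepsilon}$ edges.
\end{theorem}

Every $F \subseteq E$ defines a subsystem. Its sides $W(F)$ and $V(F)$ consist of the endpoints of its edges, so isolated vertices are always discarded. We may also \emph{split} a vertex into copies and distribute its edges among them. The copies are consecutive in each $<_t$, in an order independent of $t$. The result is again a contact system.

For the rest of this section and in Section \ref{section:Sorting}, $\alpha$ is large and $|E| \leq \alpha^4$. After repeating some positions and omitting others, we may assume that $x$ is injective and that $T$ is a dyadic interval with $|T| \leq 2\alpha^4$. The parameters $K$, $D$, $M$ are powers of two which lie between two fixed positive powers of $\alpha$.

\subsection{Refinements and sampling}

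Let $a,b \geq 1$. A non-empty system has \emph{type} $(a,b)$ if
\begin{equation*}
|E| \gtrapprox a |W|, \qquad |E| \gtrapprox b |V|.
\end{equation*}
It is \emph{regular} if in addition all degrees in $W$ are $\lessapprox a$ and all degrees in $V$ are $\lessapprox b$. In this case
\begin{equation*}
|E| \approx a|W| \approx b|V|, \qquad |V| \gtrapprox a, \qquad |W| \gtrapprox b.
\end{equation*}
A \emph{refinement} is a subset $F \subseteq E$ with $|F| \gtrapprox |E|$. Refinements preserve type and regularity. By averaging, if $F$ is partitioned into sets $F_k$, then
\begin{equation}
\label{eq:Selection}
\sum_k \big( a |W(F_k)| + b |V(F_k)| \big) \lessapprox |F| \quad \Longrightarrow \quad \text{some } F_k \text{ has type } (a,b).
\end{equation}

A \emph{$p$-sample} $R$ of a set contains each element independently with probability $p$. Fix $\alpha^{O(1)}$ subsets $A$ and a constant $C$. By Chernoff's inequality and the union bound, with probability at least $1-\alpha^{-C}$ all these subsets satisfy
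\begin{equation}
\label{eq:Sampling}
|A \cap R| \lessapprox 1 + p|A|, \qquad \text{and} \qquad |A| \lessapprox p^{-1} \ \text{ if } A \cap R = \emptyset.
\end{equation}

\begin{lemma}
\label{lem:Regular}
Every system of type $(a,b)$ has a regular subsystem of type $(a,b)$.
\end{lemma}
\begin{proof}
Delete the edges at vertices whose degree is less than a quarter of the average on their side. Then pigeonhole dyadically the original degrees of the two endpoints. We obtain a refinement $E_1$ which is regular of type $(a_1,b_1)$, with $a_1 \gtrapprox a$ and $b_1 \gtrapprox b$.

Let $p = \min(1,a/a_1)$ and $p' = \min(1,b/b_1)$. Keep the edges of $E_1$ between a $p'$-sample of $W(E_1)$ and a $p$-sample of $V(E_1)$. By \eqref{eq:Sampling}, outside an event of probability $\alpha^{-C}$, the degrees are $\lessapprox a$ and $\lessapprox b$, and the sides have $\lessapprox p'|E|/a_1$ and $\lessapprox p|E|/b_1$ vertices. The expected number of edges is $pp'|E_1|$. Some outcome outside the exceptional event has at least half as many edges, and it has type $(a,b)$.
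\end{proof}

We shall use the Sauer--Shelah lemma \cite{Sauer1972} in the following form. Let $Y \subseteq \{0,1\}^k$, and suppose that the difference of any two elements of $Y$ has at most $d-1$ sign changes, zeros being ignored. Then no $d+1$ coordinates are shattered, and hence
\begin{equation}
\label{eq:Sauer}
|Y| \leq (1+k)^d.
\end{equation}

The next lemma is a weak form of the shallow cutting lemma \cite{Matousek1992Shallow}. An element $v$ of a set $P \subseteq V$ is \emph{$S$-shallow in $P$ at $t$} if at most $|P|/S$ elements of $P$ are above $v$ at $t$, or at most $|P|/S$ are below it.

\begin{lemma}
\label{lem:Shallow}
Let $V_0 \subseteq V$ be partitioned into classes of size at least $S \geq 1$. Then $T$ can be divided into $\lessapprox S$ intervals such that, for each of them, only $\lessapprox |V_0|/S$ elements are $S$-shallow in their class at some position of the interval.
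\end{lemma}
\begin{proof}
First let there be one class $P$, and set $k = |P|/S$. By symmetry, and by passing to the common refinement of two divisions, it suffices to treat the pairs $(v,t)$ with at most $k$ elements above $v$ at $t$. Take $C\log \alpha$ independent $(2k)^{-1}$-samples of $P$. Each avoids the elements above $v$ with probability at least $1/2$. So, with high probability, for each such pair some sample has no element above $v$ at $t$.

Each sample $R$ has $\lessapprox S$ elements. Its top elements form a Davenport--Schinzel sequence of order two, so the top element changes at most $2|R|$ times \cite{SharirAgarwal1995}. If $r$ is on top throughout an interval $I$, then the set $\{ v \in P : v >_t r \text{ for some } t \in I\}$ misses $R$. By \eqref{eq:Sampling} it has $\lessapprox k$ elements. If $R$ is empty, the same applies to $P$. The common refinement of the divisions given by all samples is as required.

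For several classes, construct a division for each class $P$, and put the weight $|P|/S$ at the left endpoint of each of its intervals. The total weight is $\lessapprox |V_0|$, and each position has weight at most $|V_0|/S$. Divide $T$ into $\lessapprox S$ intervals of weight at most $2|V_0|/S$. For each $P$, such an interval meets the intervals of $P$ which start in it and at most one more. This gives the claim.
\end{proof}

\section{Sorting estimates for short systems}
\label{section:Sorting}

In this section the edges at a vertex of $W$ are confined to a much shorter interval than the edges at a vertex of $V$.

\begin{definition}
A regular system of type $(a,b)$ is \emph{$M$-short at scale $\lambda$} if $a,b \geq M$ and
\begin{itemize}
\item the edges at each $w \in W$ lie over one dyadic interval $J_w$ of length $\lambda$;
\item each $v \in V$ has at most $b/M$ edges over any dyadic interval of length $\lambda$.
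\end{itemize}
\end{definition}

In such a system $\lessapprox |E|/M$ edges lie over any dyadic interval of length $\lambda$. Consequently, if $T$ is divided into $k$ intervals, then
\begin{equation}
\label{eq:Breakpoints}
|\{ wv \in E : J_w \text{ meets more than one of the intervals} \}| \lessapprox k |E|/M.
\end{equation}

\subsection{Finite overlap}

For an edge $e = wv$, let $X(e)$ consist of $v$ and of all $u \in V$ whose order relative to $v$ is not constant on $J_w$. We call $e$ \emph{thin} if $|X(e)| \leq M^{-1/2}|V|$.

\begin{lemma}[Finite overlap]
\label{lem:Overlap}
In an $M$-short system we have
\begin{equation}
\label{eq:Overlap}
\sum_{e \in E} |X(e)| \lessapprox M^{-1} |E| |V|.
\end{equation}
In particular, all but $o(|E|)$ edges are thin. Moreover, if $u \notin X(wv) \cup X(wv')$, then $u$ is above both $v$ and $v'$ throughout $J_w$, or below both throughout $J_w$.
\end{lemma}
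\begin{proof}
For $u \neq v$ there are at most two dyadic intervals of length $\lambda$ on which the order of $u$ and $v$ is not constant. Hence $u \in X(e)$ for at most $2b/M$ edges $e$ at $v$. The sum is therefore at most $|E| + 2|V|^2 b/M$, and \eqref{eq:Overlap} follows from $|V| \gtrapprox M$. For the last claim, note that $v$ and $v'$ change their order on $J_w$ by \eqref{eq:Contact}. So $u$ cannot stay between them.
\end{proof}

\subsection{Sorting into trapezoids}

\begin{proposition}
\label{prop:Primal}
Consider a regular system of type $(a,b)$ which is $D^2$-short at scale $\lambda$, and let $\mu \geq \lambda$ be dyadic. Suppose that there are $\lessapprox D|V|$ pairs $(v,I)$ such that $I$ is a dyadic interval of length $\mu$ and $v \in V$ has an edge over $I$. Then there is a subsystem $F$ of type $(a,b/D)$ which lies over one such interval and satisfies $|V(F)| \lessapprox |V|/D$.
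\end{proposition}
\begin{proof}
Let $R$ be a $(D/|V|)$-sample of $V$. A \emph{trapezoid} is a triple $(r^-,r^+,J)$ such that $r^\pm \in R \cup \{\pm \infty\}$ and $J$ is a maximal interval on which $r^+$ is the successor of $r^-$ in $R \cup \{\pm\infty\}$. Its \emph{list} is
\begin{equation*}
\{ v \in V : r^- <_t v <_t r^+ \text{ for some } t \in J \}.
\end{equation*}
As $t$ increases, the order on $R$ changes by at most $|R|^2$ adjacent transpositions in total, and each creates three consecutive pairs. So there are $\lesssim 1+|R|^2$ trapezoids. The lists miss $R$. By \eqref{eq:Sampling} and \eqref{eq:Overlap} we can fix $R$ such that $|R| \lessapprox D$, all lists have $\lessapprox |V|/D$ elements, and at least half of the edges satisfy $X(e) \cap R = \emptyset$. We keep these edges.

Sort the edges $wv$ by the dyadic interval of length $\mu$ containing $J_w$, and by the trapezoid containing $v$ at the position $\min J_w$. Call the parts $F_k$. By Lemma \ref{lem:Overlap} all edges at $w$ fall into one part, so $\sum_k |W(F_k)| \leq |W|$.

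The positions at which a given $v$ lies in a given trapezoid form at most three intervals. Follow $v$ from left to right. The number of parts in which it occurs is at most the number of pairs $(v,I)$, plus three times the number of lists containing $v$. Hence
\begin{equation*}
\sum_k |V(F_k)| \lessapprox D|V| + D^2 \cdot |V|/D \lessapprox D|V|.
\end{equation*}
Each $V(F_k)$ is contained in a list, and we conclude by \eqref{eq:Selection}.
\end{proof}

\subsection{Sorting into cells}

A \emph{test} at the position $t$ is a function $\tau : V \to \{0,1\}$ which indicates whether $v >_t r$, for a fixed $r \in V$. Note that $\tau(v) > \tau(v')$ implies $v >_t v'$. A family of tests partitions $V$ into \emph{cells}, two elements being in the same cell if all tests agree on them. By \eqref{eq:Sauer}, $k$ tests at distinct positions define at most $(1+k)^3$ cells.

\begin{proposition}
\label{prop:Dual}
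Consider a regular system of type $(a,b)$ which is $M$-short, with $M \geq K^{20}$. There are at most $K$ tests at distinct positions in $x(E)$, and a set $E_0$ of at least $|E|/2$ thin edges, with the following properties.
\begin{enumerate}
\item[(i)] A test whose position lies in $J_w$ is constant on the $E_0$-neighbors of $w$.
\item[(ii)] Every refinement $F \subseteq E_0$ has a refinement which is partitioned into sets $F_k$ with
\begin{equation*}
|W(F_k)| \lessapprox |W|/K, \qquad \sum_k |V(F_k)| \lessapprox |V|.
\end{equation*}
Two of its edges $wv, wv'$ lie in the same part if $v,v'$ lie in the same cell.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E_1$ consist of the thin edges at those $w$ which have at least $|E|/(4|W|)$ thin edges. Then $|E_1| \geq (3/4 - o(1))|E|$. For $e = wv$ let $\tau_e(u)$ indicate whether $u >_{x(e)} v$. Draw $K$ edges $e_i = w_iv_i$ independently and uniformly from $E_1$, and use the tests $\tau_{e_i}$.

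Let $E_0$ be the set of $e \in E_1$ for which $X(e)$ contains no $v_i$. Then (i) follows from Lemma \ref{lem:Overlap}. By regularity, a given $e \in E_1$ fails to be in $E_0$ with probability $\lessapprox K M^{-1/2}$. Using also the union bound over pairs, we can fix the tests such that $|E_0| \geq |E|/2$ and
\begin{equation}
\label{eq:Diameter}
|\{ e \in E_1 : \tau_e(u) \neq \tau_e(u') \}| \lessapprox |E|/K \quad \text{if } u,u' \text{ lie in the same cell.}
\end{equation}

We turn to (ii). There are $\lesssim K^3$ cells. Those with fewer than $K^{-4}|V|$ elements account for $\lessapprox |E|/K$ edges, which we delete. For $e = wv \in F$, let $S$ be the largest power of two in $[1,K]$ such that $v$ is $S$-shallow in its cell at $x(e)$. After a refinement, $S$ does not depend on $e$. Let $F_Q$ be the set of edges of $F$ which end in the cell $Q$. We claim that
\begin{equation}
\label{eq:Bracket}
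|W(F_Q)| \lessapprox S |W|/K.
\end{equation}
This is trivial for $S = K$. Let $S < K$ and $e = wv \in F_Q$. Then $\tau_e$ takes each value on more than $|Q|/(2S)$ elements of $Q$. There are $\gtrapprox a$ edges $e' \in E_1$ at $w$. By Lemma \ref{lem:Overlap}, each $\tau_{e'}$ differs from $\tau_e$ on at most $2K^{-10}|V| \leq |Q|/(4S)$ elements. So it separates $\gtrsim |Q|^2/S$ pairs in $Q$. Summing \eqref{eq:Diameter} over all pairs in $Q$ gives
\begin{equation*}
a |W(F_Q)| \, |Q|^2/S \lessapprox |Q|^2 |E|/K,
\end{equation*}
which is \eqref{eq:Bracket}.

Apply Lemma \ref{lem:Shallow} to each remaining cell separately. This produces $\lessapprox K^4$ intervals in total. By \eqref{eq:Breakpoints} we may delete the edges $wv$ for which $J_w$ meets two intervals belonging to the cell of $v$. Now $F_Q$ is divided into $\lessapprox S$ parts. They have disjoint sets of vertices in $W$, and each has $\lessapprox |Q|/S$ vertices in $V$. Divide them further according to the vertex in $W$, so that each part has at most $\lceil |W|/K \rceil$ such vertices. By \eqref{eq:Bracket} we still need only $\lessapprox S$ parts for each $Q$. Therefore $\sum_k |V(F_k)| \lessapprox \sum_Q |Q| \leq |V|$.
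\end{proof}

\subsection{Passing to the next scale}

Throughout this subsection $G$ is regular of type $(a,b)$ and $M$-short at scale $\lambda$, with $M \geq K^{20}$ and $a \geq KM$. We are given a dyadic $\lambda' \leq \lambda$ such that the edges at each $w$ lie over $\lessapprox K$ dyadic intervals of length $\lambda'$.

Order the edges at $w$ by position. Divide them into $\lessapprox K$ \emph{runs} of consecutive edges, such that each run has at most $a/K$ edges and lies over one dyadic interval of length $\lambda'$. Splitting every $w$ into its runs gives a system $G'$ with sides $W'$ and $V$. It is regular of type $(a/K,b)$, and it is still $M$-short at scale $\lambda$.

We find subsystems of $G'$ which are smaller by a factor $K^2$. In general this costs a further factor $K$ in the degree.

\begin{proposition}
\label{prop:General}
$G'$ has a subsystem of type $(a/K^2,b)$ with $\lessapprox |E|/K^2$ edges.
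\end{proposition}
\begin{proof}
Apply Proposition \ref{prop:Dual} to $G'$ at scale $\lambda$, and fix $w \in W$. To each $E_0$-neighbor $v$ of $w$ we assign a vector $z(v)$ which consists of three blocks:
\begin{itemize}
\item the values $\tau(v)$ for the tests to the left of $J_w$, ordered by position;
\item for $s = 1,2,\ldots$, the indicator that $wv$ lies in one of the first $s$ runs;
\item the values $1-\tau(v)$ for the tests to the right of $J_w$, ordered by position.
\end{itemize}
Let $x(wv) < x(wv')$. By \eqref{eq:Contact}, $v$ is above $v'$ at $x(wv)$ and below $v'$ at $x(wv')$, and there is at most one further change of order. Hence the entries of $z(v) - z(v')$ are non-negative, except possibly on one initial or one final segment, where they are non-positive. By \eqref{eq:Sauer} with $d=2$, there are $\lessapprox K^2$ distinct vectors.

The vector $z(v)$ determines the run of $wv$, and by (i) it then determines the cell of $v$. So the partition in (ii), applied to $F = E_0$, satisfies $\sum_k |W'(F_k)| \lessapprox K^2|W|$. By \eqref{eq:Selection} some $F_k$ has type $(a/K^2,b)$. Moreover, $|W'(F_k)| \lessapprox |W'|/K \lessapprox |W|$. The regular subsystem of $F_k$ given by Lemma \ref{lem:Regular} has $\lessapprox a|W|/K^2$ edges.
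\end{proof}

If there are few lenses, the further loss in the degree can be avoided.

\begin{proposition}
\label{prop:FewLenses}
Suppose in addition that an interval $I = [t_0,t_1]$ contains all $J_w$. Suppose also that for each $u \in V$ there are at most $K^{-8}|V|$ elements whose order relative to $u$ changes twice on $I$. Then $G'$ has a subsystem of type $(a/K,b)$ with $\lessapprox |E|/K^2$ edges.
\end{proposition}
\begin{proof}
Take the tests and the set $E_0$ from Proposition \ref{prop:Dual}, applied to $G$. Divide $V$ into $K^2$ \emph{rows} of almost equal size which are intervals for $<_{t_0}$. In the same way, divide $V$ into $K^2$ \emph{columns} using $<_{t_1}$. A \emph{box} is the intersection of a row and a column. We delete from $E_0$ the $\lessapprox |E|/K$ edges which end in boxes with fewer than $K^{-5}|V|$ elements.

\smallskip

\emph{Step 1: Shallow edges.} Suppose that for at least half of the remaining edges $wv$, the element $v$ is $K^2$-shallow in its box at $x(wv)$. Apply Lemma \ref{lem:Shallow} to the remaining boxes with $S = K^2$. Delete the edges counted in \eqref{eq:Breakpoints}, and sort the shallow edges by interval. Each $w$ occurs in at most one part, and each of the $\lessapprox K^2$ parts has $\lessapprox |V|/K^2$ vertices in $V$. By \eqref{eq:Selection} one of the parts is as required.

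So we may delete the shallow edges. For each remaining edge $wv$, the box of $v$ has more than $K^{-7}|V|$ elements on either side of $v$ at $x(wv)$. Since $wv$ is thin, at least $\frac12 K^{-7}|V|$ of those on each side stay on that side throughout $J_w$.

\smallskip

\emph{Step 2: Monotonicity.} Call two elements \emph{aligned} if they share a row or a column. Let $wv$ and $wv'$ be remaining edges such that $v,v'$ are not aligned. We claim that $v,v'$ have opposite orders at $t_0$ and $t_1$.

Otherwise we may assume that the box of $v$ is above the box of $v'$ at both positions. Choose $u$ in the box of $v$ which is below $v$ throughout $J_w$. Let $u'$ be any element in the box of $v'$ which is above $v'$ throughout $J_w$. At $t = x(wv')$ we have
\begin{equation*}
u <_t v <_t v' <_t u',
\end{equation*}
whereas $u$ is above $u'$ at $t_0$ and at $t_1$. There are at least $\frac12 K^{-7}|V|$ choices of $u'$, which contradicts the hypothesis.

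So the order of $v,v'$ changes exactly once on $I$. If $x(wv) < x(wv')$, then \eqref{eq:Contact} gives
\begin{equation}
\label{eq:Monotone}
v >_t v' \ \text{ for } t_0 \leq t \leq \min J_w, \qquad v <_t v' \ \text{ for } \max J_w \leq t \leq t_1.
\end{equation}

\smallskip

\emph{Step 3: Concentrated runs.} Call a run \emph{concentrated} if at least a tenth of its remaining edges end in one row or in one column. Suppose that such runs contain half of the remaining edges. After a refinement they are all concentrated in rows, say, and after another one each run ends in a single row. Sort the edges by rows. Each run occurs in one part, and a row has $\lesssim |V|/K^2$ elements. Again \eqref{eq:Selection} gives the required subsystem.

So we may delete the concentrated runs. We now have the following property.
\begin{itemize}
\item[$(\ast)$] Any test at a position $t \in I$ with $t \leq \min J_w$ or $t \geq \max J_w$ is non-constant on at most two runs of $w$.
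\end{itemize}
Indeed, let $t \leq \min J_w$, and suppose that $\tau$ is non-constant on three runs. The first contains an element with $\tau = 0$, which is aligned with less than a fifth of the second. By \eqref{eq:Monotone}, $\tau = 0$ on four fifths of the second run. The third contains an element with $\tau = 1$, so likewise $\tau = 1$ on four fifths of the second run. This is impossible. The case $t \geq \max J_w$ is symmetric.

\smallskip

\emph{Step 4: Conclusion.} For a run $\omega$, let $k_\omega$ be the number of tests from Proposition \ref{prop:Dual} which are non-constant on $\omega$. By $(\ast)$ and (i) we have $\sum_\omega k_\omega \leq 2K|W|$. A run has at most $a/K$ edges, so after a refinement $k_\omega \lessapprox 1$ for all runs. Each run then meets at most $(1+k_\omega)^3 \lessapprox 1$ cells.

By (ii) and \eqref{eq:Selection} we find a subsystem $F$ of $G'$ of type $(a/K,b)$, which has $\rho$ runs coming from $m \lessapprox |W|/K$ vertices of $W$. Let $k = \lceil \rho/m \rceil \lessapprox K$. Divide $V(F)$ into $k$ intervals for $<_{t_0}$ of almost equal size, and sort $F$ accordingly. These intervals are separated by $k-1$ tests at $t_0$. By $(\ast)$, the number of pairs formed by a run and a part meeting it is at most $\rho + 2km \leq 5\rho$. So one of the parts has type $(a/K,b)$. Its number of edges is
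\begin{equation*}
\lessapprox \frac{b|V(F)|}{k} \lessapprox \frac{|F|}{k} \leq \frac{\rho a}{Kk} \leq \frac{ma}{K} \lessapprox \frac{|E|}{K^2}. \qedhere
\end{equation*}
\end{proof}

\section{Edge estimates for contact systems}
\label{section:Induction}

In this section we show Theorem \ref{thm:Contact}. For $2 \leq \gamma < 4$ consider the statement
\begin{itemize}
\item[$H(\gamma)$:] every non-empty contact system with all degrees at least $\alpha$ has $\gtrsim_\gamma \alpha^\gamma$ edges.
\end{itemize}
$H(2)$ is trivial. A graph with $N$ vertices and $\alpha N$ edges has a non-empty subgraph with all degrees at least $\alpha$. So $H(\gamma)$ implies that every contact system with $N$ vertices satisfies
\begin{equation}
\label{eq:EdgeBound}
|E| \lesssim_\gamma N^{\beta}, \qquad \beta = \frac{\gamma}{\gamma-1}.
\end{equation}

\begin{proposition}
\label{prop:Improvement}
Let $0 < \eta \leq 1$ and $\gamma = 4 - 2\eta$. Then $H(\gamma)$ implies $H(\gamma + \eta^3/20)$.
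\end{proposition}

\begin{proof}[Proof of (Proposition \ref{prop:Improvement} $\Rightarrow$ Theorem \ref{thm:Contact})]
Iterating from $\gamma = 2$ gives exponents which increase to $4$. Then $\beta$ in \eqref{eq:EdgeBound} decreases to $4/3$.
\end{proof}

For the rest of the section we assume $H(\gamma)$, and constants may depend on $\gamma$.

\subsection{Removing lenses}

A \emph{lens system} consists of two arrangements $W,V$, a set $\mathcal{L} \subseteq W \times V$ of \emph{lenses}, and a non-empty interval $I(e) \subseteq T$ for each lens $e$. For lenses with a common vertex $u$, on either side, we require that
\begin{equation}
\label{eq:LensSystem}
t \in I(uv) \setminus I(uv') \quad \Longrightarrow \quad v' <_t v.
\end{equation}
A lens $e$ \emph{covers} the pair $(u,t)$ if $u$ is a vertex of $e$ and $t \in I(e)$. Given a set of such pairs, called \emph{marks}, a lens \emph{survives} if it covers no mark. The next lemma follows the greedy argument of \cite{TamakiTokuyama1998}; see also \cite{Chan2003}.

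\begin{lemma}
\label{lem:Marks}
Let $D \geq 1$. In a lens system with $n$ vertices one can place $\lesssim nD$ marks such that $\lesssim n^2 D^{2-\gamma}$ lenses survive. If $D^{\gamma-1} > n$, then none survives.
\end{lemma}
\begin{proof}
Suppose that every pair is covered by at most $\theta$ lenses, where $1 \leq \theta \leq n$. Choose $x(e) \in I(e)$ for each lens, and take a $p$-sample $R$ of the vertices with $p = 1/(4\theta)$. At most $2\theta$ other lenses share a vertex with $e$ and contain $x(e)$ in their interval. Keep $e$ if both its vertices lie in $R$ and the remaining vertices of these other lenses do not. This has probability at least $p^2/2$. By \eqref{eq:LensSystem} the kept lenses form a contact system. Since $\beta \leq 2$ and $pn \geq 1/4$, we have $\mathbb{E}|R|^\beta \lesssim (pn)^\beta$. Thus \eqref{eq:EdgeBound} gives
\begin{equation}
\label{eq:LensCount}
|\mathcal{L}| \lesssim \theta^2 (n/\theta)^\beta.
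\end{equation}

Let $\theta_k = 2^{-k}n$. At the start of stage $k = 0,1,\ldots$, every pair is covered by at most $\theta_k$ surviving lenses. If $\theta_k < 1$, no lens is left. Otherwise, as long as some pair is covered by more than $\theta_{k+1}$ surviving lenses, we mark it. By \eqref{eq:LensCount} this stage uses $\lesssim n 2^{k/(\gamma-1)}$ marks. Stop at the start of the first stage with $2^k \geq D^{\gamma-1}$. We have used $\lesssim nD$ marks, and \eqref{eq:LensCount} bounds the number of survivors as claimed.
\end{proof}

A single arrangement $V$ gives a lens system whose other side is a copy of $V$ with reversed orders. The lenses are the pairs $(u,v)$ whose order changes twice, with $u <_t v$ on the middle interval, and $I(uv)$ is this interval. Condition \eqref{eq:LensSystem} follows from transitivity. In this case we identify the marks of the two copies of an element.

\subsection{Two-scale inequalities}

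Let $\ell \geq 20$ and $L$ be large integers, to be chosen in terms of $\eta$, and set $D = K^\ell$. Fix a regular system $G$ of type $(a,b)$ with $a,b \geq D^{10L}$.

We first define the scales. For $0 \leq k \leq 3L\ell$ and $e = wv$, let $J^k(e) \subseteq T$ be the largest dyadic interval containing $x(e)$ over which $w$ has at most $aK^{-k}$ edges. If $J^{k+1}(e) \neq J^k(e)$, then the parent of $J^{k+1}(e)$ lies in $J^k(e)$ and carries more than $aK^{-k-1}$ edges of $w$. In $J^k(e)$ there are at most $K$ such parents of each length. Similarly, $w$ has only $\lessapprox 1$ intervals $J^0(e)$.

Do the same on the side $V$, and pigeonhole the lengths of all these intervals. We obtain a refinement of $G$ and dyadic lengths
\begin{equation*}
\lambda_0 \geq \lambda_1 \geq \ldots, \qquad \mu_0 \geq \mu_1 \geq \ldots
\end{equation*}
with the following properties.
\begin{itemize}
\item[(U1)] Each $w \in W$ has at most $aK^{-k}$ edges over any dyadic interval of length $\lambda_k$.
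\item[(U2)] These edges lie over $\lessapprox K$ dyadic intervals of length $\lambda_{k+1}$.
\end{itemize}
The same holds for $V$, with $b$ and $\mu_k$. Both properties persist under deleting edges and splitting vertices.

\begin{definition}
Let $i,j \geq 0$ be integers and $h \geq 0$. We say that $(i,j,h)$ is \emph{reached with gain $g$} if, by deleting edges and splitting vertices in this refinement, we can obtain a system such that
\begin{itemize}
\item it has type $(aD^{-i-h}, bD^{-j})$ and $\lessapprox D^{-g}|E|$ edges;
\item the edges at each vertex of $W$ lie over one dyadic interval of length $\lambda_{i\ell}$, and those at each vertex of $V$ over one of length $\mu_{j\ell}$.
\end{itemize}
The pair $(i,j)$ is \emph{$W$-short} if $\lambda_{i\ell} \leq \mu_{(j+2)\ell}$, and \emph{$V$-short} if $\mu_{j\ell} \leq \lambda_{(i+2)\ell}$.
\end{definition}

Splitting every vertex into $\lessapprox 1$ copies, we reach $(0,0,0)$ with gain $0$.

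\begin{lemma}[Two-scale inequalities]
\label{lem:TwoScale}
Let $i,j,h \leq 2L$, and let $(i,j,h)$ be reached with gain $g$.
\begin{enumerate}
\item[(a)] $(i+1,j,h)$ and $(i,j+1,h)$ are reached with gain $g$.
\end{enumerate}
If $(i,j)$ is $W$-short, then also
\begin{enumerate}
\item[(b)] $(i,j+1,h)$ is reached with gain $g+2$;
\item[(c)] $(i+1,j+1,h)$ is reached with gain $g + \gamma - 8/\ell$;
\item[(d)] $(i+1,j+1,h+\eta)$ is reached with gain $g + 4 - 10/\ell$.
\end{enumerate}
If $h = 0$ and $(i,j)$ is $V$-short, then \emph{(b)} and \emph{(c)} hold with the sides exchanged.
\end{lemma}
\begin{proof}
For (a) we split the vertices and use (U2) $\ell$ times. The last claim follows by symmetry. So let $(i,j)$ be $W$-short.

By Lemma \ref{lem:Regular} we may assume that the system $G_1$ which reaches $(i,j,h)$ is regular. Denote its type by $(a_1,b_1) = (aD^{-i-h},bD^{-j})$, its edge set by $E_1$, and its number of vertices in $V$ by $n$. Then $|E_1| \approx nb_1$. By (U1), $G_1$ is $D^2$-short at scale $\lambda_{i\ell}$. Set $\mu = \mu_{(j+1)\ell}$. The edges at any $v$ lie over $\lessapprox D$ dyadic intervals of length $\mu$, with at most $b_1/D$ edges over each. So the subsystem given by Proposition \ref{prop:Primal} has $\lessapprox (n/D)(b_1/D)$ edges. This proves (b).

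\smallskip

For (c) and (d) we first remove most lenses. Apply Lemma \ref{lem:Marks} to the arrangement $V(E_1)$. Delete the $\lesssim nD \cdot b_1/D^2$ edges $wv$ for which $J_w$ contains a mark of $v$. For each remaining edge $e = wv$, let $I_e$ be the largest dyadic interval of length at most $\mu$ which contains $J_w$ and no mark of $v$. For fixed $v$ these intervals are equal or disjoint. If $|I_e| < \mu$, then the parent of $I_e$ contains a mark of $v$. Hence there are $\lessapprox nD$ pairs $(v,I_e)$.

Given $\Lambda>0$, there are $\lesssim n^2D^{2-\gamma}/\Lambda$ pairs $(v,I_e)$ such that $I_e$ contains the intervals of more than $\Lambda$ surviving lenses of $v$. Each pair accounts for at most $b_1/D$ edges. For a suitable
\begin{equation*}
\Lambda \approx nD^{1-\gamma}
\end{equation*}
these are at most $|E_1|/4$ edges in total, and we delete them. Now pigeonhole the length of $I_e$, and apply Proposition \ref{prop:Primal} with this length.

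We obtain a system of type $(a_1,b_1/D)$ with $\lessapprox D^{-2}|E_1|$ edges. It lies over a single dyadic interval $I$ with $\lambda_{i\ell} \leq |I| \leq \mu$, and none of its vertices in $V$ has a mark in $I$. If two of them change their order twice on $I$, they form a surviving lens with interval inside $I$. So each of them has at most $\Lambda$ such partners.

\smallskip

Let $q = \lceil (1-\eta)\ell \rceil \leq \ell$. We pass from the scale $\lambda_{i\ell}$ to the scale $\lambda_{i\ell+q}$ in $q$ steps, each of which divides the first entry of the type by $K$. Before each step we apply Lemma \ref{lem:Regular}. By (U1) the current system is then $D$-short, and $D \geq K^{20}$. If it has at least $K^8\Lambda$ vertices in $V$, we apply Proposition \ref{prop:FewLenses} and gain a factor $K^2$. Otherwise it has at most
\begin{equation}
\label{eq:BreakEven}
K^8 \Lambda b_1/D \approx K^8 D^{-\gamma}|E_1|
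\end{equation}
edges, and we carry out the remaining steps by merely splitting the vertices of $W$. No vertex of $V$ is split, so the bound $\Lambda$ persists. If the first alternative occurs $q$ times, the total factor gained is $D^2K^{2q} \geq D^\gamma$. In either case we arrive at a system of type $(a_1K^{-q}, b_1/D)$ with $\lessapprox K^8D^{-\gamma}|E_1|$ edges.

There remain $\ell - q$ steps to the scale $\lambda_{(i+1)\ell}$. If we merely split vertices, we obtain (c). If we use Lemma \ref{lem:Regular} and Proposition \ref{prop:General} at each step, we lose a further factor $K^{\ell-q} \leq D^\eta$ in the type, and we gain $K^{2(\ell-q)} \geq K^{-2}D^{2\eta}$. Since $\gamma + 2\eta = 4$, this is (d).
\end{proof}

\subsection{Induction on scales}

The hypothesis $H(\gamma)$ corresponds to a gain of $\gamma/2 = 2-\eta$ for each factor $D$ lost in the type. Up to small errors, (c) attains this rate, while (b) and (d) exceed it. The next lemma shows that (b) or (d) can be used for many steps, with the larger loss on a side which we prescribe.

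\begin{lemma}
\label{lem:Step}
Let $\ell$ and $L$ be sufficiently large in terms of $\eta$. Consider a system of type $(a,b)$ with $a,b \geq D^{10L}$. There are $A,B \geq 0$ with
\begin{equation*}
1 \leq A+B \leq 4L, \qquad 0 \leq A - B \leq 2L,
\end{equation*}
and a system of type $(aD^{-A},bD^{-B})$ with $\lessapprox D^{-g}|E|$ edges, where
\begin{equation*}
g \geq \Big( \frac{\gamma}{2} + \frac{\eta^3}{20} \Big)(A+B).
\end{equation*}
\end{lemma}
\begin{proof}
Pass to a regular subsystem and define the scales as above. Let $y = \lfloor \eta^2L/4 \rfloor$. Since $A+B \leq 4L$, it suffices to achieve
\begin{equation}
\label{eq:Excess}
g - (2-\eta)(A+B) \geq \eta^3L/5.
\end{equation}

\emph{Case 1: $(y+s,s)$ is $W$-short for all $0 \leq s < L$.} Reach $(y,0,0)$ by (a), and then apply (d) $L$ times. This gives $A = y + (1+\eta)L$, $B = L$ and $g = (4-10/\ell)L$. The left-hand side of \eqref{eq:Excess} equals
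\begin{equation*}
\eta^2L - (2-\eta)y - 10L/\ell \geq \eta^2L/2 - 10L/\ell,
\end{equation*}
which suffices for large $\ell$.

\smallskip

\emph{Case 2: $(y+s,s)$ is not $W$-short for some $0 \leq s < L$.} Then $\mu_{(s+2)\ell} < \lambda_{(y+s)\ell}$. Hence
\begin{equation}
\label{eq:Margin}
(i,s+2) \text{ is $V$-short for all } i \leq y+s-2.
\end{equation}
We first have to reach $j = s+2$ with little loss. Call a pair \emph{bad} if it is neither $W$-short nor $V$-short. If $(i,j)$ and $(i',j')$ were both bad, with $i' \geq i+2$ and $j' \leq j-2$, we would have
\begin{equation*}
\lambda_{i'\ell} \leq \lambda_{(i+2)\ell} < \mu_{j\ell} \leq \mu_{(j'+2)\ell} < \lambda_{i'\ell}.
\end{equation*}
So each value of $i+j$ is taken by at most two bad pairs, and there are $O(L)$ bad pairs with $i,j \leq 2L$. Choose an integer $0 \leq i_0 \leq \sqrt{L}$ such that only $O(\sqrt{L})$ of the pairs $(i_0+k,k)$, $0 \leq k \leq s+1$, are bad.

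Reach $(i_0,0,0)$ by (a). Then move diagonally to $(i_0+s+2,s+2,0)$, using (a) twice at bad pairs and (c), on the appropriate side, at all others. By \eqref{eq:Margin} we can then apply (b), with the sides exchanged, $y-i_0-3$ times. We end with $A = y+s-1$, $B = s+2$ and
\begin{equation*}
g \geq \gamma s + 2y - O(\sqrt{L} + L/\ell).
\end{equation*}
The left-hand side of \eqref{eq:Excess} is at least $\eta y - O(\sqrt{L} + L/\ell)$, which suffices for large $\ell$ and $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Improvement}]
Consider a contact system with all degrees at least $\alpha$. We may assume that $\alpha$ is large and that $|E| \leq \alpha^4$. Fix $\ell$ and $L$ as in Lemma \ref{lem:Step}, and let $Z$ be an integer which is large in terms of $L$ and $\eta$. Let $K$ be the largest power of two such that $D = K^\ell$ satisfies $D^Z \leq \alpha$. The system has type $(D^Z,D^Z)$.

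As long as the current type $(D^p,D^{p'})$ satisfies $p,p' \geq 10L$, we apply Lemma \ref{lem:Step}, taking for $W$ the side with the larger exponent. This preserves $|p-p'| \leq 2L$. The process stops after at most $2Z$ steps, with $p+p' \leq 22L$. In particular, the number of steps does not depend on $\alpha$, so all losses remain polylogarithmic. The final system is non-empty, and therefore
\begin{equation*}
|E| \gtrapprox D^{(\frac{\gamma}{2} + \frac{\eta^3}{20})(2Z - 22L)} \approx \alpha^{(\gamma + \frac{\eta^3}{10})(1 - \frac{11L}{Z})}.
\end{equation*}
For large $Z$ this gives $|E| \gtrsim \alpha^{\gamma + \eta^3/20}$.
\end{proof}

\section{Tangency, cutting, and incidence estimates}
\label{section:Applications}

\subsection{Proof of Theorem \ref{thm:Tangencies}}

Let $\omega(t) = (1-t^2,2t)/(1+t^2)$. To a circle with center $c$ and radius $r$ we assign the two polynomials
\begin{equation}
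\label{eq:CirclePolynomial}
q_{c,\rho}(t) = (1+t^2)\big( \langle c, \omega(t) \rangle + \rho \big), \qquad \rho = \pm r.
\end{equation}
The map $(c,\rho) \mapsto q_{c,\rho}$ is a linear bijection from $\R^3$ onto the polynomials of degree at most two. The difference $q_{c,\rho} - q_{c',\rho'}$ has a double zero at $t$ if and only if $c + \rho\,\omega(t) = c' + \rho'\omega(t)$.

After a rotation no tangency has a vertical line. Each tangency then has a normal $\omega(t)$ with a unique $t > 0$. Choose two circles at the tangency, and choose the signs of their radii such that its point is $c + \rho\,\omega(t) = c'+\rho'\omega(t)$. We obtain two polynomials $w \geq v$ which agree only at $t$. Either of them, together with $t$, determines the tangency. Thus distinct tangencies give distinct edges $wv$, and edges with a common vertex have distinct parameters $t$.

If $wv$ has parameter $t$, and $wv'$ and $w'v$ are other edges, then
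\begin{equation*}
v'(t) < w(t) = v(t) < w'(t).
\end{equation*}
Choose $x(wv)$ so close to $t$ that $v' < v$ and $w < w'$ remain true there, and such that no two of the polynomials agree at $x(wv)$. Order $V$ by increasing value and $W$ by decreasing value. This is a contact system with at most $4n$ vertices, and Theorem \ref{thm:Contact} applies. \hfill $\Box$

\subsection{Proof of Theorem \ref{thm:Cutting}}

The upper and lower halves of $n$ circles form a family of pseudo-parabolic arcs, so it suffices to treat arcs. The endpoints of their domains divide the line into $O(n)$ intervals. Build a balanced binary tree on these intervals, and cut each arc into $O(\log n)$ \emph{pieces} whose domains are nodes of the tree. Let $T$ contain one point from each gap between consecutive abscissas of endpoints and intersection points.

Suppose that two pieces meet twice, at abscissas $s < s'$. Name them $w$ and $v$ such that $w < v$ on $(s,s')$. Then $w > v$ on their common domain outside $[s,s']$. We call $wv$ a lens and set $I(wv) = T \cap (s,s')$.

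Fix an ordered pair of levels of the tree. Let $W$ and $V$ be the sets of pieces at the first and at the second level. We make $V$ into an arrangement as follows. Pieces with the same domain form a block. At the position $t$, the block whose domain contains $t$, if there is one, is on top, and the other blocks follow in a fixed order. Within a block we order by height at the position of its domain which is nearest to $t$. Any two pieces change their order at most twice. We treat $W$ in the same way, but with heights reversed.

Let $wv$ and $wv'$ be lenses, and let $t \in I(wv) \setminus I(wv')$. If $v'$ is defined at $t$, then $v'(t) < w(t) < v(t)$. If not, then $v'$ lies in a lower block than $v$. So \eqref{eq:LensSystem} holds, and the same argument applies on the other side.

This lens system has $N \lesssim n \log n$ vertices. We know $H(\gamma)$ for all $\gamma < 4$. Lemma \ref{lem:Marks} with $D^{\gamma-1} = 2N$ gives $\lesssim_\varepsilon n^{4/3+\varepsilon}$ marks such that no lens survives. Cut the pieces at these marks, for each of the $O(\log^2 n)$ pairs of levels. Every lens is now cut strictly between its two vertices, so the resulting arcs are pseudo-segments. \hfill $\Box$

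\subsection{Proof of Theorem \ref{thm:Incidences}}

We follow \cite{Szekely1997,AronovSharir2002}. Denote the number of incidences by $\mathcal{I}$. In the case of polynomials, restrict the graphs to a compact interval containing the abscissas of all points. Cut the curves into $N \lesssim_\varepsilon n^{4/3+\varepsilon}$ pseudo-segments, and join consecutive points on each of them. This draws a simple graph with $m$ vertices, at least $\mathcal{I} - N$ edges, and $O(n^2)$ crossings. By the crossing lemma, a simple graph with $m$ vertices and $e \geq 4m$ edges has $\gtrsim e^3/m^2$ crossings. Hence
\begin{equation}
\label{eq:WeakIncidences}
\mathcal{I} \lesssim_\varepsilon m^{\frac23}n^{\frac23} + m + n^{\frac43+\varepsilon}.
\end{equation}
This implies \eqref{eq:Incidences} for $m \geq n/4$.

Let $1 \leq m < n/4$. Represent the curves by their coefficients, as points in $\R^3$. The curves through a given point then lie in a plane. We use the partition theorem \cite{Matousek1992Partition}: for an integer $2 \leq s < n$, any $n$ points in $\R^3$ can be divided into classes of size between $s$ and $2s$, each enclosed in a relatively open simplex, such that every plane crosses $O(r^2)$ simplices, where $r^3 = n/s$. Here a plane crosses a simplex if it meets the simplex without containing it.

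At most two of our planes contain a given simplex, since two curves have at most two common points. Such planes account for at most $2n$ incidences. Let $m_k$ be the number of planes crossing the $k$th simplex, so that $\sum_k m_k \lesssim mr^2$. Applying \eqref{eq:WeakIncidences} to each class and using H\"older's inequality, we find
\begin{equation*}
\mathcal{I} \lesssim_\varepsilon n + r^{\frac13}m^{\frac23}n^{\frac23} + mr^2 + ns^{\frac13+\varepsilon}.
\end{equation*}
Take $s = \max(2,\lceil m^{3/2}n^{-1/2} \rceil)$. If $m^3 < n$, all terms are $\lesssim n$. Otherwise $r$ is comparable to $(n/m)^{1/2}$ and $s \lesssim m$, so the right-hand side is $\lesssim n + m^{1/2+\varepsilon}n^{5/6}$. \hfill $\Box$

\subsection{Examples}
\label{subsection:Examples}

We recall the standard constructions which show sharpness; compare \cite{TamakiTokuyama1998,Wolff1999,Elekes2002}. All parameters below are positive integers. Consider the $5k^3$ polynomials
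\begin{equation*}
w(t) = (t-p)^2 + q, \quad v(t) = 2st + c, \qquad p,s \leq k, \quad c \leq k^2, \quad q \leq 4k^2.
\end{equation*}
The graphs of $w$ and $v$ touch, at $t = p+s$, whenever $q = c + 2ps + s^2$. This gives $k^4$ distinct tangencies. After adding a large multiple of $1+t^2$ to all polynomials, \eqref{eq:CirclePolynomial} turns them into $k^4$ tangencies of $5k^3$ circles. Raising each $v$ slightly turns the tangencies into lenses which do not overlap, and each needs its own cut. So the exponent $4/3$ in Theorems \ref{thm:Tangencies} and \ref{thm:Cutting} cannot be lowered.

Next, take the $m = 3k^3l$ points $(t,y)$ with $t \leq k$ and $y \leq 3k^2l$. Take the $n = k^3l^3$ parabolas $y = c_2t^2 + c_1t + c_0$ with $c_2 \leq l$, $c_1 \leq kl$ and $c_0 \leq k^2l$. There are $k^4l^3$ incidences, which is comparable to $m^{1/2}n^{5/6}$. This covers the range $m \lesssim n \lesssim m^3$, in which the second term of \eqref{eq:Incidences} dominates. The other terms are attained by points and lines, and hence, after an inversion, by points and circles.

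\end{document}
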